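\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Confdim}{\mathrm{Confdim}}
\newcommand{\Size}{\mathrm{Size}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[Walls in conformal dimension less than two]
{Walls for hyperbolic groups of conformal dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a hyperbolic group whose boundary has conformal dimension $<2$.
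We prove that all finitely generated subgroups of $G$ are quasi-convex. If
$G$ is virtually torsion free, we prove moreover that it acts properly and
cocompactly on a CAT(0) cube complex, so that it is linear and residually
finite. Such an action was known to exist for planar boundaries, by work of
Ha\"\i ssinsky, and in conformal dimension $1$, by work of Carrasco and
Mackay.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $G$ be a non-elementary hyperbolic group. A metric on its boundary
$\partial G$ is \emph{Ahlfors $Q$--regular} if for some measure all balls of
radius $r\leq \mathrm{diam}\,\partial G$ have mass comparable to $r^Q$. The
\emph{conformal dimension} $\Confdim(\partial G)$ is the infimum of those $Q$
for which $\partial G$ has an Ahlfors $Q$--regular metric quasisymmetric to a
visual metric. This quasi-isometry invariant is the variant, due to Bourdon
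and Pajot \cite{BP}, of an invariant of Pansu. We call $G$ \emph{cubulated}
if it acts properly and cocompactly on a CAT(0) cube complex. A group is
\emph{virtually special} if it has a finite index subgroup that is the
fundamental group of a compact special cube complex \cite{HW}. Cubulated
hyperbolic groups are virtually special by Agol's theorem \cite{A}.

Bourdon proved that if $\Confdim(\partial G)<2$, then $G$ acts properly on a
Hilbert space \cite{B2}. This raises the question whether such a group is
cubulated. The answer is positive in two situations. If $\partial G$ is
planar, then $G$ is virtually a convex cocompact Kleinian group, by a theorem
of Ha\"\i ssinsky \cite{Ha}. If $\Confdim(\partial G)=1$ and $G$ has no
$2$--torsion, then Carrasco and Mackay showed that $G$ has a hierarchy over
elementary subgroups ending in elementary and virtually Fuchsian groups
\cite{CM}. There are also many groups with Menger curve boundary and
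conformal dimension in $(1,2)$ \cite{B1,BK}. For Menger boundaries, to our
knowledge, no way of obtaining walls from the dimension bound was available.
Some hypothesis on $G$ is needed: a torsion free hyperbolic group can have
property (T), and according to the recent preprint \cite{OAI} it can fail to
be residually finite.

We answer the question for all virtually torsion free groups.

\begin{thm}
\label{thm:main}
Let $G$ be a virtually torsion free hyperbolic group with
$\Confdim(\partial G)<2$. Then $G$ is cubulated and virtually special.
\end{thm}

The first half of the proof allows arbitrary torsion and gives the following.

\begin{thm}
\label{thm:qc}
Let $G$ be a hyperbolic group with $\Confdim(\partial G)<2$. Then every
finitely generated subgroup of $G$ is quasi-convex.
\end{thm}

Theorem~\ref{thm:qc} is sharp, since fundamental groups of closed fibred
hyperbolic $3$--manifolds have conformal dimension $2$. Earlier criteria for
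its conclusion require a suitable presentation, as in the perimeter method of
McCammond and Wise \cite{MW}, or assume that the group is virtually special,
as in \cite[Thm~A.2]{FLS}.

\begin{cor}
\label{cor:main}
A group $G$ as in Theorem~\ref{thm:main} is linear over $\Z$ and virtually
free-by-cyclic, and all of its finitely generated subgroups are separable.
\end{cor}

\medskip

\noindent\textbf{Strategy outline.} Our construction loosely resembles the balanced walls
of Mackay and Przytycki \cite{MP}. In a random group at density $>\frac15$
the obvious walls make sharp turns where $2$--cells have large overlap. Their
remedy is to collect such $2$--cells into \emph{tiles}, to redraw the walls
inside each tile, and only then to apply Sageev's construction. A counting
inequality limits how far the overlaps can accumulate. We have no
presentation to work with, so none of the statements of \cite{MP} applies,
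but we borrow some of its terminology.

For us a sharp turn of a connected subgraph $Y$ of the Cayley graph is a
vertex far from $Y$ that lies on a geodesic between two points of $Y$. We
replace each of these two points by a measure spread along $Y$. The resulting
balanced pair of measures detects the turn by a vector of bounded norm in a
sum of copies of $\ell^2(G)$. The counting inequality then comes from von
Neumann dimension: if $Y$ has $n$ orbits of edges under a subgroup, then it
has $O(n)$ orbits of sharp turns. This proves Theorem~\ref{thm:qc}. In
particular, from then on we may redraw walls freely, since every connected
cocompact wall is quasi-convex.

The part of the obvious walls is played by \emph{weighted walls}, which are
cocycles with values in a division ring containing $\C G$. They detect all
non-cyclic subgroups, but they are spread over the whole group, and Sageev's
construction does not apply to them. To a weighted wall we associate a
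subgroup $S$, whose cosets are our tiles, and we decompose the weighted wall
into \emph{tile-walls}, one for each tile. The level sets of the tile-walls
give genuine walls, and cutting along these reduces the problem to a single
tile. There we use a homomorphism $S\to\Z$ to replace the tile-wall by its
layers, which are simpler weighted walls. After finitely many rounds the
weighted wall becomes trivial, and we conclude using a theorem of Groves and
Manning.

The division ring is available only in the absence of torsion, and we do not
know how to remove that hypothesis from Theorem~\ref{thm:main}. Nor do we
know if the constant $2$ in Theorem~\ref{thm:main} is optimal.

\medskip

\noindent\textbf{Organisation.} Section~\ref{sec:dirichlet} recalls how the
dimension bound produces functions of finite energy. We count sharp turns and
prove Theorem~\ref{thm:qc} in Section~\ref{sec:qc}. Weighted walls are
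introduced in Section~\ref{sec:weights} and tiles in Section~\ref{sec:tiles}.
In Section~\ref{sec:walls} we pass to genuine walls, and in
Section~\ref{sec:tile-walls} we redraw the tile-walls and prove
Theorem~\ref{thm:main}.

\section{Dirichlet functions}
\label{sec:dirichlet}

In this section we recall the analytic consequence of the dimension bound
that we will use.

Fix a finite generating set $\Sigma$ of $G$. The Cayley graph $\Gamma$ has an
edge from $g$ to $gs$ for each $g\in G$ and $s\in\Sigma$. We write $|y|$ for
the word length and $(y|z)$ for the Gromov product at $1$. There are $a>0$,
$C_0\geq1$ and a metric $\varrho$ inducing the topology of
$\overline G=G\cup\partial G$ such that for all distinct
$y,z\in\overline G$ we have
\begin{equation}
\label{eq:visual}
C_0^{-1}e^{-a(y|z)}\leq\varrho(y,z)\leq C_0e^{-a(y|z)},
\end{equation}
see \cite[Ch.~11]{CDP}. The restriction of $\varrho$ to $\partial G$ is a
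visual metric.

\begin{defin}
A \emph{Dirichlet function} is a continuous function
$f\colon\overline G\to\R$ with
$$\sum_{g\in G,\ s\in\Sigma}|f(gs)-f(g)|^2<\infty.$$
\end{defin}

The following is due to Bourdon and Pajot. We include the short argument.

\begin{prop}[see \cite{BP}]
\label{prop:separate}
If $\Confdim(\partial G)<2$, then Dirichlet functions separate the points of
$\overline G$.
\end{prop}

\begin{proof}
Let $\sigma$ be an Ahlfors $Q$--regular metric on $\partial G$ quasisymmetric
to $\varrho$, where $Q<2$. Each $y\in G$ is at uniformly bounded distance from
a geodesic ray issuing from $1$. Let $\xi_y$ be the endpoint of such a ray.
Let $B_y\subset\partial G$ be the closed $\varrho$--ball of radius
$Ce^{-a|y|}$ about $\xi_y$, with $C$ so large that $\xi_z\in B_y$ for all
neighbours $z$ of $y$. Let $r_y$ be the maximum of $\sigma(\xi_y,\cdot)$ on
$B_y$.

By quasisymmetry, $B_y$ contains a $\sigma$--ball of radius comparable to
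$r_y$. The balls $B_y$ with $|y|=n$ have overlap bounded independently of
$n$. Hence the sums $\sum_{|y|=n}r_y^Q$ are uniformly bounded. Since
$\partial G$ is uniformly perfect, the identity
$(\partial G,\varrho)\to(\partial G,\sigma)$ is H\"older
\cite[Cor~11.5]{He}, so $r_y$ decays exponentially in $|y|$. As $Q<2$, we get
$\sum_yr_y^2<\infty$.

Thus every $\sigma$--Lipschitz function $u$ on $\partial G$ extends to a
Dirichlet function by $y\mapsto u(\xi_y)$. These functions separate the
points of $\partial G$. The indicator function of a point of $G$ is a
Dirichlet function as well.
\end{proof}

For the rest of the article we assume $\Confdim(\partial G)<2$.

\begin{rem}
\label{rem:partition}
Dirichlet functions form a unital algebra that is closed under composing with
Lipschitz functions. By the Stone--Weierstrass theorem it is dense in
$C(\overline G)$, and so it contains finite partitions of unity with
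arbitrarily small supports. If $V\leq G$ is quasi-convex, then $\overline V$
embeds in $\overline G$, and Dirichlet functions restrict to Dirichlet
functions on $\overline V$. Hence $\overline V$ has such partitions of unity
too.
\end{rem}

A \emph{cocycle} on a group $V$ with values in a left $V$--module $M$ is a map
$c\colon V\to M$ with $c(vw)=c(v)+vc(w)$. It is a \emph{coboundary} if
$c(v)=(v-1)x$ for some $x\in M$. Let $\lambda$ be the left regular
representation on $\ell^2(G)$. As in \cite{B2}, a Dirichlet function $f$
defines a cocycle $b_f\colon G\to\ell^2(G)$ by
$$b_f(y)(g)=f(g^{-1}y)-f(g^{-1}).$$

\begin{lem}
\label{lem:unbounded}
For each $w\in G$ of infinite order, some $b_f$ is unbounded on
$\langle w\rangle$.
\end{lem}

\begin{proof}
Choose $f$ with $f(w^{\infty})\neq f(w^{-\infty})$. For large $n$ and
$n\leq j\leq 2n$, the numbers
$b_f(w^{3n})(w^j)=f(w^{3n-j})-f(w^{-j})$ are uniformly bounded away from $0$.
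\end{proof}

\section{Quasi-convexity}
\label{sec:qc}

In this section we prove the counting inequality announced in the
Introduction.

\begin{defin}
Let $Y\subset\Gamma$ be a connected subgraph. A vertex $x$ of $\Gamma$ is an
\emph{$R$--sharp turn} of $Y$ if it is at distance $\geq R$ from $Y$ and lies
on a geodesic of $\Gamma$ joining two vertices of $Y$.
\end{defin}

\begin{prop}
\label{prop:turns}
There are constants $R,K$ with the following property. If a subgroup
$H\leq G$ preserves a connected subgraph $Y\subset\Gamma$ and has $n$ orbits
of edges in $Y$, then it has at most $Kn$ orbits of $R$--sharp turns of $Y$.
\end{prop}

Let us first deduce Theorem~\ref{thm:qc}.

\begin{proof}[Proof of Theorem~\ref{thm:qc}]
Let $H\leq G$ be finitely generated. Join $1$ to each generator of $H$ by a
path, and let $Y$ be the union of the $H$--translates of these paths. By
Proposition~\ref{prop:turns}, the $R$--sharp turns of $Y$ lie in a bounded
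neighbourhood of $H$. Every other vertex on a geodesic between two elements
of $H$ is at distance $<R$ from $Y$, which also lies in a bounded
neighbourhood of $H$.
\end{proof}

We now fix the constants. The set of pairs
$(y,z)\in\overline G\times\overline G$ with $\varrho(y,z)\geq C_0^{-1}$ is
compact. Hence by Proposition~\ref{prop:separate} there are Dirichlet
functions $f_1,\ldots,f_m$ and $0<\varepsilon\leq C_0^{-1}$ such that for each
such pair there is $i$ satisfying
\begin{equation}
\label{eq:separate}
f_i(y')-f_i(z')\geq1\quad\text{whenever }
\varrho(y,y'),\ \varrho(z,z')\leq2\varepsilon.
\end{equation}
Choose $R\geq 1$ with $C_0e^{a}e^{-aR}\leq\varepsilon$. Consider the cocycle
$b=(b_{f_1},\ldots,b_{f_m})$ with values in $\ell^2(G)^m$. Denote the standard
basis of that space by $\delta_{g,i}$. For a finitely supported measure $\mu$
on $G$ put $b(\mu)=\sum_y\mu(y)b(y)$.

\begin{lem}
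\label{lem:balance}
There is a constant $C$ such that if $1$ is an $R$--sharp turn of a connected
subgraph $Y$, then there are finitely supported probability measures
$\mu_+,\mu_-$ on the vertices of $Y$ and an index $i$ with
$$\|b(\mu_+)-b(\mu_-)\|\leq C
\quad\text{and}\quad
\langle b(\mu_+)-b(\mu_-),\delta_{1,i}\rangle\geq1.$$
\end{lem}

We will use the rapid decay property of hyperbolic groups \cite{dlH}. It says
that there is a polynomial $P$ such that for every function $u$ on $G$
supported in the ball of radius $k$, the operator
$\lambda(u)=\sum_gu(g)\lambda(g)$ has norm at most $P(k)\|u\|_2$.

\begin{proof}
Let $y_+,y_-\in Y$ be the endpoints of a geodesic through $1$. By
\eqref{eq:visual} we have $\varrho(y_+,y_-)\geq C_0^{-1}\geq\varepsilon$.
Choose an edge-path in $Y$ from $y_+$ to $y_-$, and put
$h=\varrho(y_+,\cdot)$. For $t\in(0,\varepsilon]$ let $y(t)$ be the first
vertex of the path at which $h\geq t$. Its Gromov product with the preceding
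vertex is at least $|y(t)|-1$, so
\begin{equation}
\label{eq:overshoot}
0\leq h(y(t))-t\leq C_0e^{a}e^{-a|y(t)|}\leq\varepsilon.
\end{equation}
Let $\mu_+$ be the distribution of $y(t)$ for $t$ uniform in
$(0,\varepsilon]$. It is supported within $\varrho$--distance $2\varepsilon$ of
$y_+$. Define $\mu_-$ in the same way, starting from $y_-$. For $i$ given by
\eqref{eq:separate} we obtain
$$\langle b(\mu_+)-b(\mu_-),\delta_{1,i}\rangle
=\int f_i\,d\mu_+-\int f_i\,d\mu_-\geq1.$$

By symmetry, it remains to bound $\|b(\mu_+)\|$. Fix a geodesic $[1,y]$ for
each $y\in G$. Suppose that a vertex $p$ with $|p|=k$ lies on $[1,y(t)]$. Then
$|y(t)|\geq k$ and $\varrho(p,y(t))\leq C_0e^{-ak}$, so by
\eqref{eq:overshoot} we have $|t-h(p)|\leq C_0(1+e^a)e^{-ak}$. Consequently
$$\mu_+\{y : p\in[1,y]\}\leq C_1e^{-ak},
\quad\text{where } C_1=2C_0(1+e^a)/\varepsilon.$$
For $s\in\Sigma^{\pm1}$ and $|p|=k$, let $u_{k,s}(p)$ be the $\mu_+$--measure
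of the set of $y$ such that $[1,y]$ passes from $p$ to $ps$. Put
$u_{k,s}(p)=0$ if $|p|\neq k$. Then $\|u_{k,s}\|_1\leq1$ and
$\|u_{k,s}\|_\infty\leq C_1e^{-ak}$, whence
$\|u_{k,s}\|_2^2\leq C_1e^{-ak}$. The cocycle identity gives
$b(\mu_+)=\sum_{k,s}\lambda(u_{k,s})b(s)$. Thus
$$\|b(\mu_+)\|\leq
\sum_{k\geq0}P(k)\sqrt{C_1}e^{-ak/2}\sum_s\|b(s)\|,$$
which is finite and independent of $Y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:turns}]
Let $\mathcal H\subset\ell^2(G)^m$ be the closed span of the vectors
$b(z)-b(y)$, where $y,z$ are the endpoints of an edge of $Y$. Since
$b(gz)-b(gy)=\lambda(g)(b(z)-b(y))$, this is a Hilbert $H$--module generated
by $n$ vectors. Hence its von Neumann dimension over $H$ is at most $n$ (see
\cite[Ch.~1]{L}). If $\Pi$ is the orthogonal projection to $\mathcal H$, this
means that
\begin{equation}
\label{eq:dimension}
\sum_{Hx\in H\backslash G}\ \sum_{i=1}^m\|\Pi\delta_{x,i}\|^2\leq n.
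\end{equation}

Let $x$ be an $R$--sharp turn of $Y$. Apply Lemma~\ref{lem:balance} to
$x^{-1}Y$, and let $v=\lambda(x)(b(\mu_+)-b(\mu_-))$. Then $v$ is a linear
combination of vectors $b(z)-b(y)$ with $y,z\in Y$. Since $Y$ is connected,
we have $v\in\mathcal H$. Moreover $\|v\|\leq C$ and
$\langle v,\delta_{x,i}\rangle\geq1$, so that
$\|\Pi\delta_{x,i}\|\geq C^{-1}$. By \eqref{eq:dimension} we can take
$K=C^2$.
\end{proof}

\section{Weighted walls}
\label{sec:weights}

In this section we embed $\C G$ in a division ring and show that there are
enough cocycles with values in it. From now on, until the proof of
Theorem~\ref{thm:main}, we assume that $G$ is torsion free.

The topological dimension of $\partial G$ is at most its Hausdorff dimension
in any metric, so it is at most $1$. By \cite{BM}, the cohomological dimension
of $G$ equals $\dim\partial G+1\leq2$.

The vanishing in the next statement is a case of a theorem of Bourdon
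\cite{B2}. We give a direct proof.

\begin{prop}
\label{prop:indicable}
Every nontrivial finitely generated subgroup $V\leq G$ has $b_2^{(2)}(V)=0$
and maps onto $\Z$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:qc}, the group $V$ is quasi-convex, hence hyperbolic. It
is infinite, and it has a finite classifying space and cohomological
dimension $\leq2$. Thus the first assertion implies
$$1-b_1(V)+b_2(V)=\chi(V)=-b_1^{(2)}(V)\leq0,$$
and hence the second one.

Let $X$ be the Cayley complex of a finite presentation of $V$, chosen so that
$X^{(1)}$ is simplicial. Within this proof $\varrho$ denotes the metric
\eqref{eq:visual} for $V$. The module $Z$ of real $1$--cycles of $X$ is
finitely generated and projective, and
$0\to Z\to C_1(X)\to C_0(X)$ is a resolution of $\R$. Thus $\Hom_V(Z,\R V)$ is
dense in $\Hom_V(Z,\ell^2(V))$, and it suffices to extend each element of the
former to an equivariant map $C_1(X)\to\ell^2(V)$. Taking the coefficient at
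$1$, we are given a linear functional $\theta$ on $Z$ that vanishes on the
boundaries of all but finitely many $2$--cells. We need to extend it to a
square summable $1$--cochain.

Let $\beta$ be any $1$--cochain extending $\theta$. Choose a geodesic for each
unordered pair of vertices, and let $F(y,z)=-F(z,y)$ be the value of $\beta$
on the chosen geodesic from $y$ to $z$. There is $\eta>0$ such that
\begin{equation}
\label{eq:additive}
F(y,z)+F(z,w)=F(y,w)
\quad\text{if $\{y,z,w\}$ has $\varrho$--diameter $\leq\eta$.}
\end{equation}
Indeed, we can assume that the three points are distinct. Then for small
$\eta$ their Gromov products are large, so the triangle they span is far from
$1$. Being thin, the triangle is a sum of boundaries of $2$--cells at
uniformly bounded distance from it, and $\theta$ vanishes on these.

By Remark~\ref{rem:partition}, there are Dirichlet functions
$\psi_1,\ldots,\psi_k$ on $\overline V$ with sum $1$, such that $\psi_i$ is
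supported within $\varrho$--distance $\frac18\eta$ of some $y_i\in V$. Put
$h(y)=\sum_i\psi_i(y)F(y_i,y)$. The cochain $\beta-dh$ also extends $\theta$.
All but finitely many edges $yz$ satisfy $\varrho(y,z)\leq\frac18\eta$. For
such an edge choose $j$ with $\psi_j(y)\neq0$. By \eqref{eq:additive} we have
$$h(w)=F(y_j,w)+\sum_i\psi_i(w)F(y_i,y_j)\quad\text{for }w\in\{y,z\}.$$
Since $F(y_j,z)-F(y_j,y)=F(y,z)=\beta(yz)$, we get
$$(\beta-dh)(yz)=-\sum_i\big(\psi_i(z)-\psi_i(y)\big)F(y_i,y_j).$$
Hence $\beta-dh$ is square summable.
\end{proof}

Let $\cN(G)$ be the group von Neumann algebra and let $\cU(G)$ be the algebra
of affiliated operators, which is its Ore localisation \cite[Ch.~8]{L}. We
have inclusions of $\cN(G)$--bimodules
$\cN(G)\subset\ell^2(G)\subset\cU(G)$. For $H\leq G$, let $\cD_H$ be the
smallest subring of $\cU(G)$ that contains $\C H$ and is closed under taking
those inverses that exist in $\cU(G)$. Then $\cD_H\subset\cU(H)$. We write
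$\cD=\cD_G$. Proposition~\ref{prop:indicable} allows us to use the following
theorem of Jaikin-Zapirain and L\'opez-\'Alvarez.

\begin{thm}[\cite{JL}]
\label{thm:division}
If every nontrivial finitely generated subgroup of a countable group $G$ maps
onto $\Z$, then $\cD_G$ is a division ring.
\end{thm}

The next two facts are standard.

\begin{rem}
\label{rem:direct}
The sum of the subspaces $g\cD_H$ over $gH\in G/H$ is direct. Indeed, after
multiplying a relation on the right by a common denominator from $\cN(H)$, its
terms become elements of $\ell^2(G)$ supported on distinct cosets.
\end{rem}

\begin{rem}
\label{rem:layers}
Let $\varphi\colon H\to\Z$ be an epimorphism with kernel $N$, and let
$\varphi(t)=1$. By Remark~\ref{rem:direct}, the sum $\bigoplus_jt^j\cD_N$ is a
skew Laurent polynomial ring over the division ring $\cD_N$. It is an Ore
domain, with division ring of fractions $\cD_H$. Hence $\cD_H$ embeds in the
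corresponding ring of skew Laurent series. Thus each $x\in\cD_H$ is determined
by its formal expansion
$$x=\sum_{j\geq j_0}x_j,\qquad x_j\in t^j\cD_N.$$
We call the elements $x_j\in\cD$ the \emph{$\varphi$--layers} of $x$. They do
not depend on the choice of $t$.
\end{rem}

\begin{defin}
A \emph{weighted wall} on a finitely generated subgroup $V\leq G$ is a cocycle
$c\colon V\to\cD$, where $V$ acts by left multiplication. It is \emph{trivial}
on $V'\leq V$ if its restriction to $V'$ is a coboundary.
\end{defin}

Thus the edge from $v$ to $vs$ receives the weight $vc(s)$, and the weights
around each $2$--cell add up to zero. The weighted walls on $V$ form a right
vector space over $\cD$. It has finite dimension, since a cocycle is
determined by its values on generators. Those that are trivial on a given $V'$
form a subspace.

\begin{lem}
\label{lem:detect}
For each non-cyclic finitely generated $V\leq G$ there is a weighted wall on
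$G$ that is not trivial on $V$.
\end{lem}

\begin{proof}
Suppose otherwise. Cocycles on $G$ are the solutions of a finite linear system
with coefficients in $\C G\subset\cD$. By Gaussian elimination over $\cD$,
each cocycle $G\to\cU(G)$ is a right $\cU(G)$--linear combination of weighted
walls. Hence for each Dirichlet function $f$ there is $x\in\cU(G)$ with
$b_f(v)=(v-1)x$ for all $v\in V$.

We now argue as Peterson and Thom do in \cite{PT}. Let $p_n\in\cN(G)$ be
projections increasing to $1$ with $xp_n\in\cN(G)$. Since $V$ is not amenable,
for a finite generating set $\Sigma_V$ of $V$ there is $L$ such that
$\|\xi\|\leq L\sum_{s\in\Sigma_V}\|(s-1)\xi\|$ for all $\xi\in\ell^2(G)$. Thus,
in the norm of $\ell^2(G)$,
$$\|b_f(v)p_n\|\leq2\|xp_n\|\leq2L\sum_{s\in\Sigma_V}\|b_f(s)p_n\|
\leq2L\sum_{s\in\Sigma_V}\|b_f(s)\|.$$
Letting $n\to\infty$ we see that every $b_f$ is bounded on $V$, contrary to
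Lemma~\ref{lem:unbounded}.
\end{proof}

\section{Tiles}
\label{sec:tiles}

The values of a weighted wall lie in a finitely generated left
$\C G$--submodule of $\cD$. In this section we associate tiles to such a
module, and we show that passing to layers inside a tile simplifies it. The
induction on complexity that we use is due to Hughes \cite{Hu} and
Dicks--Herbera--S\'anchez \cite{DHS}, and it also underlies \cite{JL}. We give
a self-contained version with ordinals.

Let $\oplus$ and $\otimes$ denote the natural (Hessenberg) sum and product of
ordinals. They are commutative, associative and distributive. The sum is
strictly increasing in each variable, and so is the product if the other
factor is nonzero. The ordinals below $\omega^\alpha$ are closed under
$\oplus$, and those below $\omega^{\omega^\alpha}$ are closed under both
operations.

\begin{defin}
An \emph{expression} is a formula built from the elements $qg$, where
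$q\in\C-\{0\}$ and $g\in G$, using sums, products, and inverses of expressions
whose value in $\cD$ is nonzero. Its \emph{complexity} is defined by
$\kappa(qg)=1$ and
\begin{gather*}
\kappa(E_1+E_2)=\kappa(E_1)\oplus\kappa(E_2),\qquad
\kappa(E_1E_2)=\kappa(E_1)\otimes\kappa(E_2),\\
\kappa(E_1^{-1})=\omega^{\omega^{\kappa(E_1)}}.
\end{gather*}
For nonzero $x\in\cD$, let $\kappa(x)$ be the least complexity of an expression
with value $x$, and put $\kappa(0)=0$.
\end{defin}

We have $\kappa(x+y)\leq\kappa(x)\oplus\kappa(y)$ and
$\kappa(xy)\leq\kappa(x)\otimes\kappa(y)$. In particular
$\kappa(gxh)=\kappa(x)$ for $g,h\in G$.

\begin{lem}
\label{lem:complexity}
The value of each expression $E$ can be written as $g_Eu_E$, where $g_E\in G$
and $u_E\in\cD_{S_E}$ for a finitely generated $S_E\leq G$, so that the
following holds. For each $S_E\leq H\leq G$ and each epimorphism
$\varphi\colon H\to\Z$, the $\varphi$--layers of $u_E$ satisfy:
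\begin{enumerate}[(i)]
\item $\bigoplus_{j\in A}\kappa((u_E)_j)\leq\kappa(E)$ for each finite
$A\subset\Z$;
\item if $\varphi(S_E)\neq0$, then $\kappa((u_E)_j)<\kappa(E)$ for each $j$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\varphi(S_E)=0$, then $u_E$ equals its layer of degree $0$ and (i) is
clear. Hence in each case below, after defining $S_E$, we assume
$\varphi(S_E)\neq0$. For $E=qg$ take $g_E=g$ and $S_E=1$. We continue by
induction on the length of the formula, writing $g_i,u^i,S_i$ for the data of
$E_i$. Observe that (i) and (ii) persist if we conjugate both $u^i$ and $S_i$ by
an element of $G$.

Suppose first $E=E_1+E_2$. Let $h=g_1^{-1}g_2$, and put
$$g_E=g_1,\qquad u_E=u^1+hu^2,\qquad S_E=\langle S_1,S_2,h\rangle.$$
Then $(u_E)_j=u^1_j+hu^2_{j-\varphi(h)}$. This gives (i), and also (ii) if
$\varphi$ is nonzero on $S_1$ or $S_2$. Otherwise $\varphi(h)\neq0$, so each
layer of $u_E$ is $u^1$, $hu^2$ or $0$, and (ii) holds again.

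Secondly, suppose $E=E_1E_2$. Let $u=g_2^{-1}u^1g_2$, and put
$$g_E=g_1g_2,\qquad u_E=uu^2,\qquad S_E=\langle g_2^{-1}S_1g_2,S_2\rangle.$$
Then $(u_E)_j$ is the finite sum $\sum_iu_iu^2_{j-i}$, and (i) follows by
distributivity. If $\varphi$ is nonzero on $g_2^{-1}S_1g_2$, then the finitely
many $\kappa(u_i)$ in this sum are bounded by some $\alpha<\kappa(E_1)$. By (i)
for $E_2$ we get $\kappa((u_E)_j)\leq\alpha\otimes\kappa(E_2)<\kappa(E)$. The
case $\varphi(S_2)\neq0$ is symmetric.

Finally, suppose $E=E_1^{-1}$. Let $u=g_1u^1g_1^{-1}$, and put
$$g_E=g_1^{-1},\qquad u_E=u^{-1},\qquad S_E=g_1S_1g_1^{-1}.$$
If $u_k$ is the lowest nonzero layer of $u$, then
$u^{-1}=\sum_{n\geq0}(1-u_k^{-1}u)^nu_k^{-1}$ as a series. Thus each layer of
$u_E$ is a finite sum of products of $-1$, $u_k^{-1}$ and layers of $u$. By
(ii) for $E_1$, all layers of $u$ have complexity $<\kappa(E_1)$. Hence all
these factors have complexity $<\omega^{\omega^{\kappa(E_1)}}=\kappa(E)$. The
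ordinals below $\kappa(E)$ are closed under $\oplus$ and $\otimes$, which gives
(i) and (ii).
\end{proof}

\begin{defin}
Let $M\subset\cD$ be a finitely generated left $\C G$--submodule. Its
\emph{size} $\Size(M)$ is the least value of
$\bigoplus_{x\in F}\omega^{\kappa(x)}$ over the finite generating sets
$F\subset M-\{0\}$.
\end{defin}

\begin{prop}
\label{prop:tiles}
For each such $M$ there are a finitely generated subgroup $S\leq G$ and a left
$\C S$--submodule $M_0\subset\cD_S$ such that:
\begin{enumerate}[(i)]
\item $M$ is the direct sum of the subspaces $gM_0$ over $gS\in G/S$;
\item for each epimorphism $\varphi\colon S\to\Z$, any finite set of
$\varphi$--layers of elements of $M_0$ lies in a finitely generated left
$\C G$--submodule $M'\subset\cD$ with $\Size(M')<\Size(M)$.
\end{enumerate}
\end{prop}

We call the cosets $gS$ the \emph{tiles} of $M$.

\begin{proof}
Take a generating set realising $\Size(M)$, and for each of its elements an
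expression $E$ of least complexity. The elements $u_E$ from
Lemma~\ref{lem:complexity} also generate $M$, and $\kappa(u_E)=\kappa(E)$. Let
$S$ be generated by the groups $S_E$, and let $M_0=\sum_E\C S\,u_E$. Then (i)
follows from Remark~\ref{rem:direct}.

Each layer of an element of $M_0$ is a left $\C S$--linear combination of
layers of the $u_E$. So for (ii) we can take $M'$ generated by finitely many
nonzero layers of the $u_E$. If $\varphi(S_E)=0$, then $u_E$ contributes at
most one generator, namely itself. If $\varphi(S_E)\neq0$, then by
Lemma~\ref{lem:complexity}(ii) the generators $x$ that it contributes satisfy
$\bigoplus_x\omega^{\kappa(x)}<\omega^{\kappa(E)}$. The second case occurs for
at least one $E$, since $\varphi\neq0$.
\end{proof}

\section{Walls}
\label{sec:walls}

In this section we explain how cutting along genuine walls shrinks a
hypothetical counterexample to Theorem~\ref{thm:main}.

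\begin{defin}
A subgroup of $G$ is \emph{bad} if it is finitely generated and not virtually
special.
\end{defin}

Conjugates and finite index subgroups of bad subgroups are bad, and cyclic
subgroups are not bad. By Theorem~\ref{thm:qc}, a bad subgroup $V$ is
hyperbolic and its finitely generated subgroups are quasi-convex in $V$.

A \emph{wall} in $V$ is a partition of $V$ into two nonempty sets. Its
\emph{edge boundary} is the set of edges of the Cayley graph of $V$ that join
the two sets. We need the following two theorems.

\begin{thm}[{\cite{S1}, \cite[Thm~3.1]{S2}, see also \cite[\S7]{HrW}}]
\label{thm:sageev}
Let $V$ be a hyperbolic group, with a family of walls consisting of finitely
many $V$--orbits. Suppose that the stabiliser of each wall is quasi-convex and
acts cofinitely on its edge boundary. Then $V$ acts cocompactly on the dual
$\mathrm{CAT(0)}$ cube complex, whose hyperplanes correspond to the walls. This
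complex has a vertex $o$ such that the combinatorial distance from $o$ to $vo$
is the number of walls separating $1$ from $v$.
\end{thm}

\begin{thm}[{\cite[Thms~A and~D]{GM}}]
\label{thm:GM}
Let a hyperbolic group $V$ act cocompactly on a $\mathrm{CAT(0)}$ cube complex
with quasi-convex hyperplane stabilisers. Then all cell stabilisers are
quasi-convex. If they are all virtually special, then so is $V$.
\end{thm}

Theorem~\ref{thm:GM} builds on the work of Agol \cite{A} and Wise \cite{W}.

\begin{lem}
\label{lem:cut}
Let $V$ be bad, and let $(T_\tau)_{\tau\in\cT}$ be a family of subsets of $V$
indexed by a $V$--set $\cT$, with $vT_\tau=T_{v\tau}$. Suppose that for each
$v\in V$ the number $n(v)$ of indices $\tau$ such that $T_\tau$ contains
exactly one of $1,v$ is finite. Then $n$ is bounded on some bad subgroup of
$V$.
\end{lem}

\begin{proof}
Let $X$ be the Cayley complex of a finite presentation of $V$, and let $k$ be
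the maximum of $n$ on the generators. Each edge of $X$ lies in the edge
boundary of $T_\tau$ for at most $k$ indices $\tau$. For each $\tau$, make the
edge boundary of $T_\tau$ into the vertex set of a graph, in which two edges of
$X$ are adjacent if they lie in a common $2$--cell. Call the components of
these graphs \emph{hypergraphs}.

The boundary path of a $2$--cell traverses the edge boundary of $T_\tau$ an
even number of times, always in the same hypergraph. Since $X$ is simply
connected, each hypergraph is therefore the edge boundary of a unique wall.
Each edge lies in at most $k$ hypergraphs, and $V$ acts freely and cofinitely
on the edges. It follows that there are finitely many orbits of hypergraphs,
and that the stabiliser of each one acts freely and cofinitely on its vertices.
As hypergraphs are connected and locally finite, these stabilisers are finitely
generated, hence quasi-convex.

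By Theorems~\ref{thm:sageev} and~\ref{thm:GM}, some cell of the dual cube
complex has bad stabiliser $V'$. The orbit $V'o$ is bounded, so the number of
walls separating $1$ from $v\in V'$ is bounded. If $T_\tau$ contains exactly one
of $1,v$, then a path from $1$ to $v$ traverses some hypergraph of $T_\tau$ an
odd number of times, and the corresponding wall separates $1$ from $v$. Each
hypergraph comes from at most $k$ indices $\tau$, so $n$ is bounded on $V'$.
\end{proof}

Applying Lemma~\ref{lem:cut} to the sets $T_j=\{v:\varphi(v)\geq j\}$, where
$j\in\Z$, for which $n(v)=|\varphi(v)|$, we get:

\begin{cor}
\label{cor:kernel}
If $V$ is bad, then the kernel of any homomorphism $\varphi\colon V\to\Z$
contains a bad subgroup.
\end{cor}

\section{Tile-walls}
\label{sec:tile-walls}

In this section we prove the following, which is the main step towards
Theorem~\ref{thm:main}.

\begin{prop}
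\label{prop:main}
Every weighted wall on a bad subgroup $V$ is trivial on some bad subgroup of
$V$.
\end{prop}

\begin{defin}
Let $c$ be a weighted wall on $V$ with values in a module $M$, and let $S,M_0$
be as in Proposition~\ref{prop:tiles}. For a tile $i=gS$ write $M_i=gM_0$. The
\emph{tile-wall} $c^i\colon V\to M_i$ is the composition of $c$ with the
projection to the summand $M_i$.
\end{defin}

The cocycle identity says that
\begin{equation}
\label{eq:tilewall}
c^{vi}(vw)=c^{vi}(v)+vc^i(w)\quad\text{for }v,w\in V.
\end{equation}
In particular, $c^i$ restricts to a weighted wall on any finitely generated
subgroup of $V$ stabilising the tile $i$. The next lemma reduces
Proposition~\ref{prop:main} to such weighted walls.

\begin{lem}
\label{lem:localise}
If $V$ is bad, then there are a bad subgroup $V'\leq V$ and a finite set $J$ of
tiles, each stabilised by $V'$, such that $c-\sum_{i\in J}c^i$ restricts to a
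coboundary on $V'$.
\end{lem}

\begin{proof}
Let $\cT$ be the set of pairs $(i,x)$, where $i$ is a tile and $x\in M_i$. By
\eqref{eq:tilewall}, the formula $v(i,x)=(vi,c^{vi}(v)+vx)$ defines an action of
$V$ on $\cT$, for which the family of level sets
$$T_{(i,x)}=\{w\in V: c^i(w)=x\}$$
is equivariant. The number $n(v)$ is twice the number of tiles $i$ with
$c^i(v)\neq0$, so it is finite. By Lemma~\ref{lem:cut}, it is bounded on a bad
subgroup $V'$.

Let $\chi_w\colon\cT\to\{0,1\}$ be the indicator function of the set of all pairs
$(i,c^i(w))$. Then $v\chi_w=\chi_{vw}$ and $\|\chi_w-\chi_1\|_2^2=n(w)$. Thus
$V'$ acts by isometries on the affine Hilbert space $\chi_1+\ell^2(\cT)$, and
the orbit of $\chi_1$ is bounded. Let $p$ be the circumcentre of this orbit. It
is a $V'$--invariant function on $\cT$ lying in the closed convex hull of the
orbit. Hence $p\geq0$ and $\sum_xp(i,x)\leq1$ for each $i$.

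Let $J$ be the set of tiles $i$ with $p(i,x)\leq\frac12$ for all $x$. For
$i\notin J$, let $x^i\in M_i$ be the unique element with $p(i,x^i)>\frac12$.
Since $p-\chi_1\in\ell^2(\cT)$, the set $J$ is finite and all but finitely many
$x^i$ vanish. By the invariance of $p$, the set $J$ is $V'$--invariant, and
$x^{vi}=c^{vi}(v)+vx^i$ for $v\in V'$ and $i\notin J$. Summing over $i\notin J$
and writing $x=\sum_{i\notin J}x^i$, we obtain
$$c(v)-\sum_{i\in J}c^i(v)=x-vx\quad\text{for }v\in V'.$$
It remains to replace $V'$ by the finite index subgroup fixing each element
of $J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We argue for all $V$ and $c$ simultaneously, by transfinite induction on the
size of a finitely generated module $M$ containing $c(V)$. Let $S$ and $M_0$ be
as in Proposition~\ref{prop:tiles}.

\begin{claim}
Every weighted wall $c'\colon U\to M_0$ on a bad subgroup $U\leq S$ is trivial
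on some bad subgroup of $U$.
\end{claim}

\begin{proof}
Since $S$ contains a bad subgroup, it is nontrivial. By
Proposition~\ref{prop:indicable} there is an epimorphism
$\varphi\colon S\to\Z$. Let $N$ be its kernel. By Corollary~\ref{cor:kernel} we
can assume $U\leq N$.

Let $c'_j(v)$ be the $\varphi$--layer of $c'(v)$ of degree $j$. Taking layers
commutes with left multiplication by $\cD_N$, so each $c'_j$ is a weighted wall
on $U$. Applying Proposition~\ref{prop:tiles}(ii) to its values on generators of
$U$, we see that $c'_j$ takes values in a module of size $<\Size(M)$. The space
of weighted walls on $U$ has finite dimension, so finitely many of the $c'_j$
span a subspace containing all of them. We apply the induction hypothesis to
these finitely many in turn, each time passing to a smaller bad subgroup. We
obtain a bad subgroup $U'\leq U$ on which all the $c'_j$ are trivial.

Fix $w\in U'-\{1\}$, so that $w-1$ is invertible in $\cD_N$. Since $c'_j$ is a
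coboundary on $U'$, we have
$$c'_j(v)=(v-1)(w-1)^{-1}c'_j(w)\quad\text{for }v\in U',\ j\in\Z.$$
As $(v-1)(w-1)^{-1}\in\cD_N$, this says that $c'(v)$ and
$(v-1)(w-1)^{-1}c'(w)$ have the same layers. Hence they are equal, and $c'$ is
trivial on $U'$.
\end{proof}

Now take $V'$ and $J$ from Lemma~\ref{lem:localise}. For $i=gS\in J$ we have
$g^{-1}V'g\leq S$, and $u\mapsto g^{-1}c^i(gug^{-1})$ is a weighted wall on
$g^{-1}V'g$ with values in $M_0$. By the Claim, $c^i$ is trivial on a bad
subgroup of $V'$. Treating the tiles of $J$ one after another, we reach a bad
subgroup of $V'$ on which all $c^i$ with $i\in J$ are trivial. By
Lemma~\ref{lem:localise}, $c$ is trivial on it as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $G$ is torsion free, and suppose that it is bad. Choose a
finite basis of the space of weighted walls on $G$, and apply
Proposition~\ref{prop:main} to the restrictions of its elements in turn. We get
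a bad subgroup $V$ on which every weighted wall on $G$ is trivial. Since $V$ is
not cyclic, this contradicts Lemma~\ref{lem:detect}. Thus $G$ is virtually
special.

In general, a torsion free finite index subgroup of $G$ has the same conformal
dimension as $G$, so $G$ is again virtually special. In particular, a finite
index subgroup of $G$ is cubulated. Its hyperplane stabilisers are quasi-convex
in $G$, and any two points of $\partial G$ are separated by a hyperplane. Hence
$G$ itself is cubulated, by the boundary criterion of Bergeron and Wise
\cite[Thm~1.4]{BW}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A virtually special hyperbolic group is linear over $\Z$, and its quasi-convex
subgroups are separable \cite{HW}. By Theorem~\ref{thm:qc} these are all the
finitely generated subgroups. Kielak and Linton proved that a virtually special
hyperbolic group of cohomological dimension $\leq2$ with $b_2^{(2)}=0$ is
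virtually free-by-cyclic, where the free kernel may have infinite rank
\cite{KL}. By Proposition~\ref{prop:indicable} this applies to a torsion free
finite index subgroup of $G$.
\end{proof}

\begin{rem}
The bound on the conformal dimension was used only through
Proposition~\ref{prop:separate} and the inequality $\dim\partial G\leq1$. Thus
Theorem~\ref{thm:qc} holds whenever Dirichlet functions separate the points of
$\partial G$, and Theorem~\ref{thm:main} holds for all virtually torsion free
such $G$ with $\dim\partial G\leq1$.
\end{rem}

\begin{thebibliography}{CDP90}

\bibitem[Ago13]{A} I.~Agol, \emph{The virtual Haken conjecture}, with an
appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013).

\bibitem[BW12]{BW} N.~Bergeron and D.~T.~Wise, \emph{A boundary criterion for
cubulation}, Amer. J. Math. \textbf{134} (2012).

\bibitem[BM91]{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively
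curved groups}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[Bou97]{B1} M.~Bourdon, \emph{Immeubles hyperboliques, dimension
conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem[Bou16]{B2} M.~Bourdon, \emph{Cohomologie et actions isom\'etriques
propres sur les espaces $L_p$}, in: Geometry, topology, and dynamics in
negative curvature, London Math. Soc. Lecture Note Ser. 425, 2016.

\bibitem[BK15]{BK} M.~Bourdon and B.~Kleiner, \emph{Some applications of
$\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces}, Groups Geom.
Dyn. \textbf{9} (2015).

\bibitem[BP03]{BP} M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et
espaces de Besov}, J. Reine Angew. Math. \textbf{558} (2003).

\bibitem[CM22]{CM} M.~Carrasco and J.~M.~Mackay, \emph{Conformal dimension of
hyperbolic groups that split over elementary subgroups}, Invent. Math.
\textbf{227} (2022).

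\bibitem[CDP90]{CDP} M.~Coornaert, T.~Delzant and A.~Papadopoulos,
\emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441,
Springer, 1990.

\bibitem[DHS04]{DHS} W.~Dicks, D.~Herbera and J.~S\'anchez, \emph{On a theorem
of Ian Hughes about division rings of fractions}, Comm. Algebra \textbf{32}
(2004).

\bibitem[FLS26]{FLS} S.~P.~Fisher, M.~Linton and P.~S\'anchez-Peralta,
\emph{Coherent RFRS groups}, arXiv:2603.16763 (2026).

\bibitem[GM23]{GM} D.~Groves and J.~F.~Manning, \emph{Hyperbolic groups acting
improperly}, Geom. Topol. \textbf{27} (2023).

\bibitem[HW08]{HW} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes},
Geom. Funct. Anal. \textbf{17} (2008).

\bibitem[Ha\"\i15]{Ha} P.~Ha\"\i ssinsky, \emph{Hyperbolic groups with planar
boundaries}, Invent. Math. \textbf{201} (2015).

\bibitem[dlH88]{dlH} P.~de~la~Harpe, \emph{Groupes hyperboliques, alg\`ebres
d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris
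S\'er.~I Math. \textbf{307} (1988).

\bibitem[Hei01]{He} J.~Heinonen, \emph{Lectures on analysis on metric spaces},
Springer, 2001.

\bibitem[HW14]{HrW} G.~C.~Hruska and D.~T.~Wise, \emph{Finiteness properties of
cubulated groups}, Compos. Math. \textbf{150} (2014).

\bibitem[Hug70]{Hu} I.~Hughes, \emph{Division rings of fractions for group
rings}, Comm. Pure Appl. Math. \textbf{23} (1970).

\bibitem[JL20]{JL} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The
strong Atiyah and L\"uck approximation conjectures for one-relator groups},
Math. Ann. \textbf{376} (2020).

\bibitem[KL24]{KL} D.~Kielak and M.~Linton, \emph{Virtually free-by-cyclic
groups}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[L\"uc02]{L} W.~L\"uck, \emph{$L^2$-invariants: theory and applications
to geometry and $K$-theory}, Springer, 2002.

\bibitem[MP15]{MP} J.~M.~Mackay and P.~Przytycki, \emph{Balanced walls for
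random groups}, Michigan Math. J. \textbf{64} (2015).

\bibitem[MW05]{MW} J.~P.~McCammond and D.~T.~Wise, \emph{Coherence, local
quasiconvexity, and the perimeter of $2$-complexes}, Geom. Funct. Anal.
\textbf{15} (2005).

\bibitem[Ope26]{OAI} OpenAI, \emph{A torsion-free hyperbolic group that is not
residually finite}, preprint (2026), github.com/openai/math.

\bibitem[PT11]{PT} J.~Peterson and A.~Thom, \emph{Group cocycles and the ring
of affiliated operators}, Invent. Math. \textbf{185} (2011).

\bibitem[Sag95]{S1} M.~Sageev, \emph{Ends of group pairs and non-positively
curved cube complexes}, Proc. London Math. Soc. \textbf{71} (1995).

\bibitem[Sag97]{S2} M.~Sageev, \emph{Codimension-$1$ subgroups and splittings
of groups}, J. Algebra \textbf{189} (1997).

\bibitem[Wis21]{W} D.~T.~Wise, \emph{The structure of groups with a quasiconvex
hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

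\end{thebibliography}

\end{document}
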